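\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathcal Z}
\newcommand{\tZ}{\tilde{\mathcal Z}}
\newcommand{\Lc}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title{Existence of a stationary locally homogeneous solution of the undamped stochastic Navier-Stokes equations in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
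\maketitle

\begin{abstract}
The Navier-Stokes equations in the whole 3D space, without damping, are driven by a spatially homogeneous Gaussian noise of arbitrary finite intensity. A statistically stationary martingale solution with homogeneous velocity increments is constructed, as postulated in Kolmogorov's theory of turbulence. It has finite mean dissipation, satisfies a local energy inequality and is isotropic if the noise is. The proof combines a frame attached to a fluid particle, a Hardy space estimate of the pressure and local compactness in nonmetric spaces. An example shows that a stationary solution of finite energy density need not exist.
\end{abstract}

\section{Introduction.}

Let $\nu>0$. We study the stochastic Navier-Stokes equations
\begin{equation}\label{NS}
du+\bigl[(u\cdot\nabla)u-\nu\Delta u+\nabla p\bigr]dt=dW,\qquad \dv u=0,
\end{equation}
in $\R^3$. The Wiener process $W$ is divergence-free and its law is invariant under translations of space. It supplies energy at a finite rate $\eps$ per unit volume.

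Kolmogorov's theory \cite{K41} starts from the postulate that there is a flow whose velocity increments are statistically stationary, homogeneous and isotropic. Whether \eqref{NS} has such a solution in infinite volume has, to the best of our knowledge, been an open problem. On a torus stationary solutions exist, but the energy balance gives only
\begin{equation}\label{diss}
\nu\,\E|\nabla u|^2\le\eps
\end{equation}
uniformly in the period. This bound controls neither the velocity nor the speed at which large eddies carry small ones past a fixed observer.

We solve the existence problem for every $\nu$ and every such noise. The results are the following.
\begin{itemize}
\item Equations \eqref{NS} have a stationary martingale solution with homogeneous increments. It satisfies \eqref{diss} and a local energy inequality, and it can be chosen isotropic if the noise is isotropic, see Theorem \ref{T:main}.
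\item Seen from a fluid particle, all stationary periodic solutions satisfying \eqref{diss} form a tight family, uniformly in the period and in the Reynolds number, see Theorem \ref{T:limit} and Corollary \ref{C:K41}.
\item The passage to increments is necessary. For some smooth isotropic noises no stationary solution has finite energy density, see Section \ref{S:example}.
\end{itemize}

The construction begins with a stationary periodic solution $u$. We follow a trajectory $X$ of its mollified velocity and put
$$v(t,x)=u(t,x+X(t))-\dot X(t).$$
Since the noise is white in time, $v$ solves the same equations with a new noise of the same law. By incompressibility $v$ is again stationary. Its average near the origin is zero, so \eqref{diss} now bounds $v$ locally.

Two further estimates are needed. The pressure and its gradient are not controlled, but in the moving frame only the Hessian matters, and
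$$\E|\nabla^2p|\le C\,\E|\nabla u|^2$$
with $C$ independent of the period. The local energy cannot be estimated in the usual way, because no third moment is available. However, the drift of its square root is bounded by a quantity that is only quadratic in $v$.

To pass to the limit we use the method of Brze\'zniak and Motyl \cite{BM}. They replace the compact embedding, which fails in unbounded domains, by weak convergence in the energy spaces, continuity in an auxiliary dual space and strong convergence on bounded sets. They then apply Jakubowski's theorem \cite{Jak} in the resulting nonmetric space. Section \ref{S:comp} adapts this scheme to fields of infinite energy whose drift is only of bounded variation in time.

Stationary martingale solutions in bounded domains are due to Flandoli and G\c{a}tarek \cite{FG}. Homogeneous solutions of the Cauchy problem were constructed by Vishik and Fursikov \cite{VF}, and isotropic ones in \cite{DFK}. For homogeneous noise see Capi\'nski and Peszat \cite{CP} and Basson \cite{Bas}, who also proves the local energy inequality. The energy bounds for the stochastic Cauchy problem grow with time. The stationary solutions that we know of in unbounded domains rely on a Poincar\'e inequality \cite{BMO,Zhao} or on a damping term \cite{BF,Liang}. Undamped space-time stationary solutions are known for the Burgers equation \cite{DGR,Dun}.

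Several of our tools are borrowed. The moving frame is the quasi-Lagrangian frame of Belinicher and L'vov \cite{BL}, and the invariance of a homogeneous field seen from a particle goes back to Port and Stone \cite{PS}. The pressure bound comes from Coifman, Lions, Meyer and Semmes \cite{CLMS}, and the bound on the separation of trajectories from Crippa and De Lellis \cite{CDL}. Our form of the local energy inequality removes the harmonic part of the pressure, in the spirit of Wolf \cite{Wolf}.

Let us state what is not proved. We claim neither uniqueness nor equality in \eqref{diss}. The spatial average of $\nabla v$ is a random matrix, and we do not know whether it vanishes. If it does not, the eddies much larger than any fixed scale survive as a uniform background strain and rotation. We do not decide whether finite energy is possible for noises with short-range correlations. Finally, Kolmogorov's wording also asks the increments to be independent of the velocity at a reference point. Frisch, Bec and Aurell \cite{FBA} observed that this agrees with the dynamics only asymptotically. In our formulation the reference point moves with the fluid and its velocity is subtracted.

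Section \ref{S:setting} introduces the spaces and operators, and Section \ref{S:comp} the compactness results. The notions of solution are given in Section \ref{S:NS}. The main theorem is proved in Section \ref{S:exist}. Section \ref{S:example} contains the example and Section \ref{S:Re} treats small viscosity. The pressure estimate is proved in the Appendix.

\section{Functional setting}\label{S:setting}

\subsection{Notations.}
We write $B_R$ for the ball of radius $R$ about the origin and $(\cdot,\cdot)$ for the $L^2$ pairing, extended to distributions. Repeated indices are summed, and $(a\otimes b,\nabla\psi)=\int a_ib_j\partial_i\psi_j$. The space of divergence-free fields in $C_c^\infty(\R^3;\R^3)$ is denoted by $\V$. The average over $\T_L=\R^3/L\mathbb Z^3$ is denoted by $\av{\cdot}$, and $\hat\psi(k)=\int e^{-ik\cdot x}\psi\,dx$.

\subsection{Basic definitions}
Let $\Lc=L^2_{loc}([0,\infty)\times\R^3;\R^3)$ and $\W=C([0,\infty);H^{-1}_{loc})$, with their Fr\'echet topologies. Let
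$$
\tZ=\Lc\cap\bigcap_{m\in\mathbb N}L^2_w(0,m;H^1(B_m)),\qquad
\Z=\tZ\cap\bigcap_{m\in\mathbb N}L^\infty_{w*}(0,m;L^2(B_m)).
$$
The subscripts indicate the weak and weak star topologies, and each intersection carries the supremum of the topologies involved. A convergent sequence is bounded in each of the corresponding norms. Hence, by interpolation,
\begin{equation}\label{L3}
v_n\to v\ \text{ in }\Z\quad\Longrightarrow\quad v_n\to v\ \text{ in }L^3_{loc}([0,\infty)\times\R^3).
\end{equation}

\subsection{Some operators}
Fix a radial function $\rho\in C_c^\infty(B_1)$ with $\rho\ge0$ and $\int\rho=1$. For $\delta\in(0,1]$ let $J_\delta$ be the convolution with $\delta^{-3}\rho(\cdot/\delta)$, and let $J_0$ be the identity. Put
$$Sf=f-\rho*f.$$
Let $N(x)=(4\pi|x|)^{-1}$ and $\Gamma=N-\rho*N$. Then $-\Delta\Gamma=\delta_0-\rho$, and $\Gamma$ vanishes outside $B_1$ because $\rho$ is radial. Thus for every distribution $p$
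\begin{equation}\label{Sp}
Sp=\Gamma*(-\Delta p).
\end{equation}
For divergence-free fields $a,b$ define
$$
\pi(a,b)=\partial_i\partial_j\Gamma*(a_ib_j),\qquad g(a,b)=\partial_i\rho*(a_ib)-(a\cdot\nabla)(\rho*b).
$$
By the support of $\Gamma$ and the Calder\'on-Zygmund inequality, for $1<s<\infty$,
\begin{equation}\label{CZ}
\|\pi(a,b)\|_{L^s(B_R)}+\|g(a,b)\|_{L^s(B_R)}\le C_{R,s}\|a\|_{L^{2s}(B_{R+1})}\|b\|_{L^{2s}(B_{R+1})}.
\end{equation}

\begin{lemma}\label{L:pressure}
Let $a,b\in H^1(\T_L)$ be divergence-free and let $p$ be a periodic solution of $-\Delta p=\partial_ia_j\,\partial_jb_i$. Then
$$\av{|\nabla^2p|}\le C\av{|\nabla a|^2}^{1/2}\av{|\nabla b|^2}^{1/2},$$
where $C$ is an absolute constant.
\end{lemma}

The proof is given in the Appendix.

\section{Compactness results.}\label{S:comp}

\subsection{Deterministic compactness criterion}
Fix fields $\psi_i\in C_c^\infty(\R^3;\R^3)$, $i\in\mathbb N$, such that for each $m$ those supported in $B_m$ are dense in $L^2(B_m)$. The next lemma is a variant of \cite[Lemmas 3.1 and 3.3]{BM}. The coordinates $(v,\psi_i)$ take the place of the auxiliary dual space used there.

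\begin{lemma}\label{L:comp}
A set $\mathcal K\subset\tZ$ is relatively compact if for all $i,m$
\begin{itemize}
\item[(i)] $\mathcal K$ is bounded in $L^2(0,m;H^1(B_m))$,
\item[(ii)] $\{(v(\cdot),\psi_i):v\in\mathcal K\}$ is relatively compact in $L^2(0,m)$.
\end{itemize}
If $\mathcal K$ is also bounded in every $L^\infty(0,m;L^2(B_m))$, it is relatively compact in $\Z$.
\end{lemma}

\begin{proof}
For each $m$ and $\eta>0$ there are a constant $C$ and a finite set $I$ of indices, with $\psi_i$ supported in $B_m$ for $i\in I$, such that
\begin{equation}\label{Lions}
\|f\|_{L^2(B_m)}\le\eta\|f\|_{H^1(B_m)}+C\sum_{i\in I}|(f,\psi_i)|,\qquad f\in H^1(B_m).
\end{equation}
Otherwise there would be a sequence bounded in $H^1(B_m)$, of unit $L^2$ norm and converging weakly to zero. This contradicts the Rellich Theorem.

Any sequence in $\mathcal K$ has a subsequence which converges in all the weak topologies and whose coordinates converge in every $L^2(0,m)$. Apply \eqref{Lions} to the difference of two of its terms and integrate the square in time. Since $\eta$ is arbitrary, the subsequence is Cauchy in $\Lc$. The weak topologies are metrizable on bounded sets, so the assertion follows.
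\end{proof}

\subsection{Tightness criterion}

\begin{cor}\label{C:tight}
Let $v_n$ be random fields such that for all $i,m$
\begin{itemize}
\item[(a)] $\sup_n\E\|v_n\|^2_{L^2(0,m;H^1(B_m))}<\infty$,
\item[(b)] $(v_n(\cdot),\psi_i)=\alpha_{n,i}+\beta_{n,i}$, where $\sup_n\E\,\mathrm{Var}_{[0,m]}\alpha_{n,i}<\infty$ and the $\beta_{n,i}$ are Brownian motions with variances bounded in $n$.
\end{itemize}
Then their laws are tight on $\tZ$. They are tight on $\Z$ if in addition
\begin{itemize}
\item[(c)] $\sup_n\E\|v_n\|_{L^\infty(0,m;L^2(B_m))}<\infty$ for all $m$.
\end{itemize}
\end{cor}

\begin{proof}
Consider the norms in (a) and (c), the total variations in (b) and the norms of $\beta_{n,i}$ in $C^{1/4}[0,m]$. By the Chebyshev inequality these countably many quantities are simultaneously bounded by constants independent of $n$, outside an event of arbitrarily small probability. Under these bounds $\alpha_{n,i}$ is bounded in $L^2(0,m)$ and in variation. Condition (ii) of Lemma \ref{L:comp} then follows from the theorems of Helly and Arzel\`a-Ascoli.
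\end{proof}

\subsection{The Skorokhod Theorem}

\begin{theorem}[Jakubowski \cite{Jak}]\label{T:Jak}
Suppose that countably many continuous real functions separate the points of a topological space. Then every tight sequence of laws on this space has a subsequence which can be realized by almost surely convergent random variables on one probability space.
\end{theorem}

Pairings with countably many test functions separate the points of $\tZ\times\W$ and of $\Z\times\W$, so the theorem applies to both spaces.

\section{Stochastic Navier-Stokes equations}\label{S:NS}

\noindent\textbf{Assumptions.}
\begin{description}
\item[(A.1)] $Q$ is a finite measure on $\R^3$ with values in nonnegative Hermitian $3\times3$ matrices, such that $Q(-dk)=\overline{Q(dk)}$ and $Q(dk)k=0$. We put $\eps(Q)=\frac12\tr Q(\R^3)$.
\item[(A.2)] $W$ is a $Q$-Wiener process for a filtration $(\mathcal F_t)$. That is, $W$ is adapted, has paths in $\W$ and starts from zero, and for $s<t$ the increment $W(t)-W(s)$ is a centred Gaussian field independent of $\mathcal F_s$ with
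$$\E(W(t)-W(s),\psi)^2=(t-s)\,\sigma_Q(\psi)^2,\qquad\sigma_Q(\psi)^2=\int\hat\psi^*Q(dk)\hat\psi .$$
\end{description}
Note that $\E|W(t,x)|^2=2\eps(Q)t$ and
\begin{equation}\label{sigma}
\sigma_Q(\psi)^2\le2\eps(Q)\|\psi\|_{L^1}^2 .
\end{equation}
The noise is called isotropic if its law is invariant under the maps $f\mapsto Of(O^{-1}\cdot)$, $O\in O(3)$. The same word is used for solutions.

\begin{definition}\label{D:sol}
A \textbf{martingale solution} of \eqref{NS} consists of a stochastic basis, a $Q$-Wiener process $W$ and a divergence-free $\tZ$-valued random variable $v$ with the following properties. The restriction of $v$ to $[0,t]$ is $\mathcal F_t$-measurable for each $t$, and almost surely
\begin{equation}\label{weak}
-\int_0^\infty\theta'\,(v-W,\varphi)\,dt=\int_0^\infty\theta\,\bigl[(v\otimes v,\nabla\varphi)+\nu(v,\Delta\varphi)\bigr]dt
\end{equation}
for all $\varphi\in\V$ and $\theta\in C_c^\infty(0,\infty)$. The pressure is a distribution $p$ such that
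$$\nabla p=\partial_t(W-v)-\dv(v\otimes v)+\nu\Delta v.$$

The solution is \textbf{suitable} if $v\in\Z$ almost surely and, with $w=Sv$, every nonnegative $\phi\in C_c^\infty((0,\infty)\times\R^3)$ satisfies almost surely
\begin{equation}\label{LEI}
\begin{split}
2\nu\iint\phi|\nabla w|^2\le{}&\iint\Bigl[|w|^2(\partial_t\phi+\nu\Delta\phi+v\cdot\nabla\phi)+2\pi(v,v)\,w\cdot\nabla\phi\Bigr]\\
&+2\iint\phi\,\bigl[w\cdot g(v,v)+\eps'(Q)\bigr]+2\int_0^\infty(S(\phi w),dW).
\end{split}
\end{equation}
Here $\eps'(Q)=\frac12\int|1-\hat\rho|^2\tr Q(dk)$.
\end{definition}

Inequality \eqref{LEI} is the local energy inequality of \cite{CKN}, written for the part $w$ of the velocity that remains after the smooth field $\rho*v$ is subtracted. By \eqref{Sp} the harmonic part of the pressure does not enter it.

\begin{definition}\label{D:hom}
A martingale solution is \textbf{stationary} if the law of $(v(\tau+\cdot),W(\tau+\cdot)-W(\tau))$ does not depend on $\tau\ge0$. It is \textbf{locally homogeneous} if the following two conditions hold.
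\begin{description}
\item[(H.1)] For almost every $t$ and every $h\in\R^3$, the fields $v(t,\cdot+h)-(\rho*v)(t,h)$ and $v(t,\cdot)$ have the same law.
\item[(H.2)] For every $h\in\R^3$ the solution of $\dot Y=(\rho*v)(t,Y)$, $Y(0)=h$, is almost surely global, and
$$v^h(t,x)=v(t,x+Y(t))-\dot Y(t)$$
has the same law in $\Lc$ as $v$.
\end{description}
\end{definition}

Condition (H.1) says that $\int\rho\,v(t)=0$ and that the joint laws of the increments of $v(t)$ are invariant under translations. Condition (H.2) says that the space-time statistics do not depend on the particle from which the flow is observed. The equation for $Y$ has a unique maximal solution, because $\rho*v\in L^2(0,m;C^1(B_m))$ for all $m$.

\section{Existence of solutions}\label{S:exist}

\begin{theorem}\label{T:main}
Let $\nu>0$, let $Q$ satisfy (A.1) and let $\eps=\eps(Q)$. Then \eqref{NS} has a suitable, stationary and locally homogeneous martingale solution. For every bounded open set $D\subset(0,\infty)\times\R^3$,
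\begin{equation}\label{bounds}
\nu\,\E\iint_D|\nabla v|^2\le\eps|D|,\qquad\E\,|\nabla^2p|(D)\le\frac{C\eps}{\nu}|D|,
\end{equation}
where $|\nabla^2p|$ is the total variation measure and $C$ is an absolute constant. If the noise is isotropic, the solution can be chosen isotropic.
\end{theorem}

The solution is not an affine function of $x$ unless $Q$ is concentrated at the origin. Indeed, $S$ annihilates affine fields, whereas $(Sv,\varphi)$ has the martingale part $(W,S\varphi)$.

\subsection{Periodic approximation}

Let $L>0$ and $\delta\in[0,1]$, and let $Q$ be carried by $\frac{2\pi}L\mathbb Z^3\setminus\{0\}$. On $\T_L$ consider
\begin{equation}\label{per}
du+\bigl[(J_\delta u\cdot\nabla)u-\nu\Delta u+\nabla p\bigr]dt=dW,\qquad\dv u=0,\qquad\av u=0 .
\end{equation}

\begin{definition}
A \textbf{periodic state} with parameters $(L,\delta,Q)$ is a martingale solution $(u,W)$ of \eqref{per} with three properties. The paths of $u$ are weakly continuous in $L^2(\T_L)$ and locally square integrable in $H^1(\T_L)$. The law of $(u,W)$ is invariant under time shifts and spatial translations. Finally, $\nu\E\av{|\nabla u(t)|^2}\le\eps(Q)$.
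\end{definition}

For $\delta=0$ stationary solutions with this bound are given by the Galerkin construction of \cite{FG}. For $\delta>0$ and finitely supported $Q$, every derivative of $J_\delta u$ is bounded by the $L^2$ norm of $u$. Hence \eqref{per} is globally well posed in $L^2$ and its solutions are smooth in $x$ at positive times. The energy identity and the Krylov-Bogoliubov argument give a stationary solution satisfying the bound. In both cases a translation by an independent vector, uniformly distributed on $\T_L$, produces a periodic state.

Let $\Phi_t$ be the flow of $\rho*u$ and let $X(t)=\Phi_t(0)$. This is an adapted $C^1$ path. Define
\begin{equation}\label{frame}
v(t,x)=u(t,x+X(t))-\dot X(t),\qquad q(t,x)=p(t,x+X(t)),\qquad
\tilde W(t,x)=\int_0^tW(ds,x+X(s)).
\end{equation}
Then $\int\rho\,v(t)=0$ for all $t$. Theorem \ref{T:main} will be deduced from the following result.

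\begin{theorem}\label{T:limit}
Fix $\nu,\eps>0$. Consider periodic states with parameters $(L_n,\delta_n,Q_n)$ such that $L_n\to\infty$, $\delta_n\to0$, $\eps(Q_n)\le\eps$ and $Q_n\to Q$ vaguely. Define $(v_n,\tilde W_n)$ by \eqref{frame}.
\begin{itemize}
\item[(i)] The laws of $(v_n,\tilde W_n)$ are tight on $\tZ\times\W$. Every limit point is the law of a stationary, locally homogeneous martingale solution of \eqref{NS} which satisfies \eqref{bounds}.
\item[(ii)] If moreover $\delta_n>0$, the $Q_n$ are finitely supported and $\eps(Q_n)\to\eps(Q)$, then this solution is suitable.
\end{itemize}
\end{theorem}

\subsection{The moving frame}

In this subsection and the next we consider one periodic state with $\eps(Q)\le\eps$ and write $J=J_\delta$. Constants may depend on $\nu$, $\eps$ and $\rho$, but not on $L$, $\delta$ or $Q$.

\begin{lemma}\label{L:frame}
\begin{itemize}
\item[(a)] $\tilde W$ is a $Q$-Wiener process. For every $\psi\in C_c^\infty(\R^3;\R^3)$ with $\int\psi=0$,
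\begin{equation}\label{veq}
d(v,\psi)=\bigl[(Jv\otimes v,\nabla\psi)+\nu(v,\Delta\psi)-(\nabla q,\psi)\bigr]dt+(d\tilde W,\psi).
\end{equation}
Moreover, $-\Delta q=\partial_i\partial_j\bigl((Jv)_iv_j\bigr)$.
\item[(b)] For all $t$ and $h$, the field $u(t,\cdot+\Phi_t(h))$ has the law of $u(0)$. The pair $(v,\tilde W)$ is stationary and satisfies (H.1) and (H.2).
\end{itemize}
\end{lemma}

\begin{proof}
(a) The $k$-th Fourier coefficient of $\tilde W$ is the integral of the adapted phase $e^{ik\cdot X}$ against that of $W$. Such phases do not change the joint quadratic variations, so the L\'evy Theorem gives the first assertion.

Let $\tilde u=u(\cdot+X)=v+\dot X$. The product rule, applied to each Fourier coefficient, gives
$$d\tilde u=\bigl[-\bigl((J\tilde u-\dot X)\cdot\nabla\bigr)\tilde u+\nu\Delta\tilde u-\nabla q\bigr]dt+d\tilde W .$$
We have $J\tilde u-\dot X=Jv$, $\nabla\tilde u=\nabla v$ and $(\tilde u,\psi)=(v,\psi)$. This yields \eqref{veq}. The formula for $\Delta q$ follows by taking the divergence.

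(b) For a bounded measurable functional $F$, $\tau\ge0$ and $y\in\T_L$, put
$$F_\tau(y)=F\bigl(u(\tau+\cdot,y+\cdot),\ W(\tau+\cdot,y+\cdot)-W(\tau,y+\cdot)\bigr).$$
Translating $(u,W)$ by $y$ turns $F_\tau(\Phi_\tau(0))$ into $F_\tau(\Phi_\tau(y))$. The expectation of the latter is therefore independent of $y$. Since $\rho*u$ is divergence-free, $\Phi_\tau$ preserves the Lebesgue measure on $\T_L$. Thus for every $h$
\begin{equation}\label{palm}
\E F_\tau(\Phi_\tau(h))=\E\av{F_\tau\circ\Phi_\tau}=\E\av{F_\tau}=\E F_0(0).
\end{equation}
This proves the first assertion. It also shows that $v(t)$ has the law of $u(0)-\int\rho\,u(0)$, which gives (H.1).

The pair $(v,\tilde W)$ is a measurable function of $(u,W)$, because the integral in \eqref{frame} can be computed by parts. Its time shift by $\tau$ is the same function of the pair appearing in $F_\tau(\Phi_\tau(0))$. So \eqref{palm} implies stationarity.

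Finally, the trajectory in (H.2) is $Y(t)=\Phi_t(h)-\Phi_t(0)$. Hence $v^h$ is obtained from $u(\cdot,\cdot+h)$ in the same way as $v$ is obtained from $u$, and the two have the same law.
\end{proof}

\subsection{A priori estimates}

\begin{lemma}\label{L:est}
For all $t\ge0$, $T>0$, $R\ge1$, $h\ne0$ and all bounded Borel sets $K\subset\R^3$,
\begin{gather}
\nu\,\E\int_K|\nabla v(t)|^2\le\eps|K|,\qquad\E\int_K|\nabla^2q(t)|\le\frac{C\eps}\nu|K|,\qquad\E\|v(t)\|^2_{H^1(B_R)}\le C_R,\label{E1}\\
\E\sup_{t\le T}\log\frac{|Y(t)|}{|h|}\le CT,\label{E2}
\end{gather}
where $Y$ is the trajectory in (H.2). The constant $C$ in \eqref{E1} is absolute.
\end{lemma}

\begin{proof}
By Lemma \ref{L:frame}(b), $(\nabla v(t),\nabla^2q(t))$ has the translation invariant law of $(\nabla u(0),\nabla^2p(0))$. The first bound follows. The second follows from Lemma \ref{L:pressure} with $a=Ju$ and $b=u$. The third is a consequence of the Poincar\'e inequality in $B_R$, since $\int\rho\,v(t)=0$.

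Let $M(t,\cdot)$ be the Hardy-Littlewood maximal function of $|\nabla(\rho*u)(t)|$. Then $\av{M^2}\le C\av{|\nabla u|^2}$, and by scaling $C$ does not depend on $L$. The pointwise inequality $|f(x)-f(y)|\le C|x-y|\,(\mathcal M|\nabla f|(x)+\mathcal M|\nabla f|(y))$ for the maximal operator $\mathcal M$, see \cite{CDL}, gives
$$|\dot Y(t)|\le C|Y(t)|\bigl(M(t,\Phi_t(h))+M(t,\Phi_t(0))\bigr).$$
By Lemma \ref{L:frame}(b) both values of $M$ have second moment at most $C\eps/\nu$. Integration in time proves \eqref{E2}.
\end{proof}

Let $\psi$ be supported in $B_R$ and have zero integral. Then $(\nabla q,\psi)$ is unchanged when a constant vector is subtracted from $\nabla q$. By the Poincar\'e inequality in $L^1(B_R)$, the drift in \eqref{veq} is at most $C_R\|\psi\|_{C^2}\,\mathcal N_R(t)$, where
\begin{equation}\label{drift}
\mathcal N_R(t)=1+\|v(t)\|^2_{L^2(B_{R+1})}+\|\nabla^2q(t)\|_{L^1(B_R)},\qquad\E\,\mathcal N_R(t)\le C_R .
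\end{equation}

\begin{lemma}\label{L:energy}
Let $\delta>0$ and let $Q$ be finitely supported. Then \eqref{LEI} holds with equality, when $W$ is replaced by $\tilde W$ and the terms $v\cdot\nabla\phi$, $\pi(v,v)$, $g(v,v)$ by $Jv\cdot\nabla\phi$, $\pi(Jv,v)$, $g(Jv,v)$. Moreover,
\begin{equation}\label{E3}
\E\sup_{t\le T}\|v(t)\|_{L^2(B_R)}\le C_{R,T}.
\end{equation}
\end{lemma}

\begin{proof}
Write $w=Sv$, $\pi=\pi(Jv,v)$ and $g=g(Jv,v)$. By \eqref{Sp} and Lemma \ref{L:frame}(a) we have $Sq=\pi$. Since $S$ annihilates constants, applying it to the equation for $\tilde u$ gives
$$dw=\bigl[-(Jv\cdot\nabla)w+g+\nu\Delta w-\nabla\pi\bigr]dt+d(S\tilde W),\qquad\dv w=0 .$$
All fields are smooth in $x$, and the quadratic variation of $S\tilde W(\cdot,x)$ has trace $2\eps'(Q)t$. The It\^o formula for $\int\phi|w|^2$ proves the first assertion.

Take now $\phi=\chi^2$, where $\chi\in C_c^\infty(B_{R+1})$, $0\le\chi\le1$ and $\chi=1$ on $B_R$. Put
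$$y(t)=\bigl(1+\|\chi w(t)\|_{L^2}^2\bigr)^{1/2}.$$
Each cubic term in the It\^o formula contains the factor $\chi w$. By the Schwarz inequality and \eqref{CZ} with $s=2$,
$$
\int\Bigl||w|^2Jv\cdot\nabla\phi+2\pi\,w\cdot\nabla\phi+2\phi\,w\cdot g\Bigr|\le C_R\,y\,\|v\|^2_{L^4(B_{R+3})}\le C_R\,y\,\|v\|^2_{H^1(B_{R+3})}.
$$
The remaining drift terms are bounded above by $C_R(1+\|v\|^2_{L^2(B_{R+2})})$. The square root is concave and $y\ge1$, so
$$dy\le C_R\bigl(1+\|v\|^2_{H^1(B_{R+3})}\bigr)dt+y^{-1}\bigl(S(\chi^2w),d\tilde W\bigr).$$
By \eqref{sigma} the quadratic variation of the last term is at most $C_R\,dt$. Estimate \eqref{E1} and the Doob inequality now give $\E\sup_{t\le T}y(t)\le C_{R,T}$.

It remains to bound $\rho*v$. Let $x\in B_R$, let $e$ be a unit vector and take $\psi=(\rho(\cdot-x)-\rho)e$ in \eqref{veq}. Then $(v,\psi)=e\cdot(\rho*v)(x)$, and hence
$$
\sup_{t\le T}\|\rho*v(t)\|_{L^\infty(B_R)}\le C_R\Bigl(\|v(0)\|_{L^2(B_{R+1})}+\int_0^T\mathcal N_{R+1}\,dt+\sup_{t\le T}\|\tilde W(t)\|_{L^2(B_{R+1})}\Bigr).
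$$
The right-hand side has expectation at most $C_{R,T}$. As $v=w+\rho*v$, we obtain \eqref{E3}.
\end{proof}

\subsection{Tightness}

\begin{lemma}\label{L:tight}
In Theorem \ref{T:limit} the laws of $(v_n,\tilde W_n)$ are tight on $\tZ\times\W$. Under the assumptions of part (ii) they are tight on $\Z\times\W$.
\end{lemma}

\begin{proof}
We verify the hypotheses of Corollary \ref{C:tight}. Condition (a) is contained in \eqref{E1}, and (c) is \eqref{E3}. For (b), put $\psi=\psi_i-\rho\int\psi_i$. This field has zero integral and $(v_n,\psi_i)=(v_n,\psi)$. The required decomposition is therefore \eqref{veq}, and its bounds are \eqref{drift} and \eqref{sigma}.

The Gaussian processes $\tilde W_n$ satisfy
$$\E\|\tilde W_n(t)-\tilde W_n(s)\|^4_{L^2(B_R)}\le C_R|t-s|^2.$$
Their tightness on $\W$ follows from the Kolmogorov criterion and the compact embedding of $L^2(B_R)$ in $H^{-1}(B_R)$.
\end{proof}

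\subsection{Proof of Theorem \ref{T:limit}}

Take any subsequence. By Lemma \ref{L:tight} and Theorem \ref{T:Jak} we may pass to a further subsequence and change the probability space so that
$$(v_n,\tilde W_n)\to(v,W)\quad\text{almost surely in }\tZ\times\W .$$
In case (ii) the convergence holds in $\Z\times\W$. We write $J_n=J_{\delta_n}$.

\medskip\noindent\textit{Step 1. The noise and the equation.}
Let $\mathcal F_t$ be the augmented $\sigma$-field generated by the restrictions of $v$ and $W$ to $[0,t]$. For each $n$, the increments of $\tilde W_n$ after time $t$ are independent of the restriction of $(v_n,\tilde W_n)$ to $[0,t]$. Independence is preserved under convergence in law. The measures $Q_n$ are uniformly bounded and $\hat\psi$ vanishes at infinity, so $\sigma_{Q_n}(\psi)\to\sigma_Q(\psi)$ for each test function. Thus $W$ is a $Q$-Wiener process for $(\mathcal F_t)$.

Every $\varphi\in\V$ has zero integral and satisfies $(\nabla q,\varphi)=0$. Hence \eqref{veq} gives \eqref{weak} for $(v_n,\tilde W_n)$, with $J_nv_n\otimes v_n$ in place of $v\otimes v$. Since $v_n\to v$ and $J_nv_n\to v$ in $\Lc$, we obtain \eqref{weak} in the limit.

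By \eqref{veq}, in the sense of distributions,
$$\nabla^2q_n=\nabla\bigl[\partial_t(\tilde W_n-v_n)-\dv(J_nv_n\otimes v_n)+\nu\Delta v_n\bigr].$$
The right-hand side converges to $\nabla^2p$. Both bounds in \eqref{bounds} follow from \eqref{E1}, lower semicontinuity and the Fatou Lemma.

\medskip\noindent\textit{Step 2. Stationarity and condition (H.1).}
Time shifts are continuous on $\Lc\times\W$, so the limit is stationary.

The map $T_hf=f(\cdot+h)-(\rho*f)(h)$ is continuous on $L^2_{loc}(\R^3)$. Let $F$ be bounded and continuous on this space and let $\theta\in C_c(0,\infty)$. By Lemma \ref{L:frame}(b),
$$\E\int\theta\,F(T_hv_n(t))\,dt=\E\int\theta\,F(v_n(t))\,dt .$$
Convergence in $\Lc$ implies convergence in $L^2_{loc}(\R^3)$ in measure with respect to $t$. So this identity holds for $v$ as well. We use it for a countable family of $F$ that determines laws and for all rational $h$. Since $T_hf$ is continuous in $h$, (H.1) follows.

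\medskip\noindent\textit{Step 3. Condition (H.2).}
Fix $h$, and let $Y_n$ and $Y$ be the trajectories associated with $v_n$ and $v$. If $h=0$, they vanish identically. Suppose $h\ne0$. Almost surely $\rho*v_n\to\rho*v$ in $L^2(0,m;C^1(B_m))$ for all $m$. By the Gronwall Lemma, $Y_n\to Y$ uniformly on compact subintervals of the interval of existence of $Y$.

If $Y$ explodes before time $T$, then $\sup_{t\le T}|Y_n(t)|\to\infty$. By \eqref{E2} and the Fatou Lemma this event has probability zero. Thus $Y$ is global, $\dot Y_n\to\dot Y$ in $L^2_{loc}$, and $v_n^h\to v^h$ in $\Lc$. Since $v_n^h$ and $v_n$ have the same law, so do $v^h$ and $v$. This proves part (i).

\medskip\noindent\textit{Step 4. The local energy inequality.}
Assume the hypotheses of (ii), fix $\phi$ and put $w_n=Sv_n$. We first treat the stochastic integral. The fields $F_n=S(\phi w_n)$ have a common compact support and converge almost surely in $L^2$ to $F=S(\phi w)$. Let $F_n^\eta$ be the mollification of $F_n$ in space and time at scale $\eta$, with a kernel that uses only past times. Then
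\begin{equation}\label{byparts}
\int(F_n^\eta,d\tilde W_n)=-\int(\partial_tF_n^\eta,\tilde W_n)\,dt\ \longrightarrow\ \int(F^\eta,dW)\qquad\text{almost surely as }n\to\infty .
\end{equation}
By \eqref{sigma} the quadratic variation of $\int(F_n-F_n^\eta,d\tilde W_n)$ is at most $C_\phi\|F_n-F_n^\eta\|^2_{L^2}$. As $\eta\to0$, this tends to zero almost surely and uniformly in $n$, because $(F_n)$ converges in $L^2$. These integrals therefore tend to zero in probability, uniformly in $n$, and the same holds for $F$. It follows that
$$\int(F_n,d\tilde W_n)\to\int(F,dW)\qquad\text{in probability.}$$
The same approximation shows that each stochastic integral is a limit in probability of continuous functionals of $(v_n,\tilde W_n)$. So the identity of Lemma \ref{L:energy} remains valid on the new probability space.

By \eqref{L3}, the fields $v_n$, $J_nv_n$ and $w_n$ converge in $L^3_{loc}$. By \eqref{CZ} with $s=3/2$, the terms $\pi(J_nv_n,v_n)$ and $g(J_nv_n,v_n)$ converge in $L^{3/2}_{loc}$ to $\pi(v,v)$ and $g(v,v)$. No mass of $Q_n$ escapes to infinity, so $\eps'(Q_n)\to\eps'(Q)$. Finally, $\iint\phi|\nabla w_n|^2$ is weakly lower semicontinuous. Passing to the limit along a subsequence, we obtain \eqref{LEI}. \qed

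\subsection{Proof of Theorem \ref{T:main}}

An atom of $Q$ at the origin adds to $W$ a Brownian motion constant in $x$. This changes neither \eqref{weak} nor \eqref{LEI}, so we may assume $Q(\{0\})=0$.

Take $L_n=n$ and $\delta_n=1/n$. Let $(\zeta_k)$ be the partition of unity by tensor products of tent functions centred at the points $k\in\frac{2\pi}n\mathbb Z^3$. Let $P_k$ be the orthogonal projection onto $k^\perp$, and define $Q_n$ by
$$Q_n(\{k\})=P_k\Bigl(\int\zeta_k\,dQ\Bigr)P_k,\qquad 0<|k|\le n .$$
These finitely supported measures satisfy (A.1) and $\eps(Q_n)\le\eps$. The map $k\mapsto P_k$ is continuous away from the origin and $P_kQ(dk)P_k=Q(dk)$. Hence $Q_n\to Q$ vaguely and $\eps(Q_n)\to\eps$. Theorem \ref{T:limit} now gives the required solution.

Suppose that the noise is isotropic. Since $\rho$ is radial, applying a fixed $O\in O(3)$ to $(v,W)$ gives another solution with all the stated properties. We choose $O$ according to the Haar measure, independently of $(v,W)$, and include it in $\mathcal F_0$, following the averaging used in \cite{DFK}. The resulting solution is isotropic. \qed

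\section{An example}\label{S:example}

We first show that the noise forces a lower bound on the energy of any stationary solution, homogeneous or not. Fix a nonzero $\varphi\in\V$ supported in $B_1$ and put $\varphi_r=r^{-3}\varphi(\cdot/r)$.

\begin{lemma}\label{L:lower}
Let $v$ be a stationary martingale solution of \eqref{NS} and let
$$e(r)=\frac1{|B_r|}\,\E\int_0^1\!\!\int_{B_r}|v|^2\,dx\,dt .$$
Then for all $r>0$
\begin{equation}\label{lower}
\sigma_Q(\varphi_r)^2\le C_\varphi\Bigl(\frac{e(r)^{3/2}}r+\frac{\nu\,e(r)}{r^2}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $e(r)<\infty$. Fix $t>0$. By \eqref{weak}, for almost every $s$,
$$(W(s+t)-W(s),\varphi_r)=(v(s+t)-v(s),\varphi_r)-\int_s^{s+t}\bigl[(v\otimes v,\nabla\varphi_r)+\nu(v,\Delta\varphi_r)\bigr]d\tau .$$
Take absolute values and expectations, and average over $s\in(0,1)$. Stationarity gives
$$\sqrt t\,\sigma_Q(\varphi_r)\le C_\varphi\,e(r)^{1/2}+C_\varphi\,t\Bigl(\frac{e(r)}r+\frac{\nu\,e(r)^{1/2}}{r^2}\Bigr).$$
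Dividing by $\sqrt t$ and minimizing over $t$ proves \eqref{lower}.
\end{proof}

Let $2<\gamma<3$ and
$$Q(dk)=P_k\,|k|^{-\gamma}\,\mathbf 1_{\{|k|\le1\}}\,dk .$$
This measure satisfies (A.1), and the corresponding noise is isotropic and smooth in $x$. For $r\ge1$,
$$\sigma_Q(\varphi_r)^2=r^{\gamma-3}\int_{|k|\le r}|\hat\varphi(k)|^2|k|^{-\gamma}\,dk\ge c\,r^{\gamma-3}.$$
By Lemma \ref{L:lower}, for every $\nu>0$ every stationary martingale solution satisfies
$$e(r)\ge c\,r^{2(\gamma-2)/3}\qquad\text{for all large }r .$$
Thus no stationary solution has finite energy density, although Theorem \ref{T:main} provides one with homogeneous increments. As $\gamma\to3$, the exponent in this lower bound approaches Kolmogorov's value $2/3$.

\section{Large boxes and small viscosity}\label{S:Re}

Part (i) of Theorem \ref{T:limit} allows $\delta_n=0$, so it applies to stationary solutions of the unmodified equations. Consider a periodic state with $\delta=0$, viscosity $\nu$ and $\eps=\eps(Q)>0$. Its Kolmogorov length is $\eta=(\nu^3/\eps)^{1/4}$. The field
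$$(\nu\eps)^{-1/4}\,u\bigl((\nu/\eps)^{1/2}t,\ \eta x\bigr)$$
is a periodic state with period $L/\eta$, unit viscosity and unit energy input. We say that it is written in Kolmogorov units.

\begin{cor}\label{C:K41}
Take any sequence of periodic states with $\delta_n=0$ and $L_n/\eta_n\to\infty$, with arbitrary viscosities and nonzero noises. Write them in Kolmogorov units and pass to the frame \eqref{frame}. Then the laws of the velocities are tight on $\tZ$. Every limit point is the law of a stationary, locally homogeneous solution of \eqref{NS}, with $\nu=1$ and some noise satisfying (A.1), for which $\E|\nabla v|^2\le1$.
\end{cor}

\begin{proof}
The rescaled spectral measures all have trace mass $2$, so every subsequence has a vaguely convergent subsequence. Apply Theorem \ref{T:limit}(i) with $\nu=\eps=1$.
\end{proof}

For a fixed box and noise and $\nu\to0$, the rescaled spectral measures concentrate at the origin, and the limit solves the unforced equations. Kolmogorov's first similarity hypothesis asserts that the statistics in these units have a universal limit. Corollary \ref{C:K41} gives limits along subsequences. It does not show that they are universal, nor that they are nonzero in the unforced case.

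\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{L:pressure}]
We use two facts about the Hardy space $\mathcal H^1(\R^3)$. If $A,B\in L^2$, $\dv A=0$ and $\curl B=0$, then $\|A\cdot B\|_{\mathcal H^1}\le C\|A\|_{L^2}\|B\|_{L^2}$, see \cite[Theorem II.1]{CLMS}. The operator $\nabla^2(-\Delta)^{-1}$ is bounded from $\mathcal H^1$ to $L^1$, see \cite[Chapter III]{Stein}.

By scaling and density we may assume that $L=1$ and that $a,b$ are smooth. Subtracting constants, we may also assume that they have zero mean. Then $a=\curl\alpha$ and $b=\curl\beta$ with smooth periodic $\alpha,\beta$. Choose $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$ and put
$$a^R=\curl\bigl(\chi(\cdot/R)\alpha\bigr),\qquad b^R=\curl\bigl(\chi(\cdot/R)\beta\bigr),\qquad p^R=(-\Delta)^{-1}\partial_i\partial_j(a^R_ib^R_j).$$
We have $-\Delta p^R=\sum_i\partial_ia^R\cdot\nabla b^R_i$, and each summand is the product of a divergence-free field and a gradient. Therefore, as $R\to\infty$,
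$$\|\nabla^2p^R\|_{L^1}\le C\|\nabla a^R\|_{L^2}\|\nabla b^R\|_{L^2}\le CR^3\Bigl(\av{|\nabla a|^2}^{1/2}\av{|\nabla b|^2}^{1/2}+o(1)\Bigr).$$
The function $p^R-p$ is harmonic in $B_{2R}$. By the $L^2$ boundedness of the Riesz transforms, its norm in $L^2(B_{2R})$ is $O(R^{3/2})$. The interior estimates for harmonic functions give $|\nabla^2(p^R-p)|=O(R^{-2})$ on $B_R$. It remains to divide $\|\nabla^2p\|_{L^1(B_R)}$ by $|B_R|$ and let $R\to\infty$.
\end{proof}

\end{document}
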